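\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{oss}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{teo}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lemma}[defin]{Lemma}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\begin{center}
{\large \textbf{A CRITERION FOR GEOMETRICALLY BOUNDING\\ HYPERBOLIC LINK COMPLEMENTS}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.2in}

\noindent ABSTRACT: We determine which fundamental shadow link complements are the geodesic boundary of an orientable finite-volume hyperbolic $4$-manifold. This family contains the eight-component example of Slavich. The proof rests on a general criterion: a hyperbolic $3$-manifold bounds a hyperbolic $4$-manifold with holonomy in the rational points of a given admissible quadratic form if and only if it does so at the level of bundles. For forms over a field other than $\Q$, the criterion holds in every dimension.

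\section{Introduction}

The following notion goes back to Long and Reid \cite{LR}.

\begin{defin}
A complete finite-volume hyperbolic manifold $M$ \emph{geometrically bounds} if it is isometric to the whole boundary of an orientable, complete, finite-volume hyperbolic manifold $\cX$ with totally geodesic boundary.
\end{defin}

There are obstructions in dimension three. If $\cX$ is compact, then $\eta(M)$ is an integer \cite{LR}. If $M$ has cusps, the non-rectangular ones must be similar in pairs \cite{KRR}. On the positive side, Slavich \cite{S1} found a link with eight components whose complement geometrically bounds. The same was later shown for the Borromean rings \cite{Ma} and the figure-eight knot \cite{S2}. Large families of examples come from the embedding theorems of \cite{KReS,KRiS}, which produce a geometric boundary when $M$ has a free orientation-reversing involution. We are not aware of a general result that works without such an involution.

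Slavich's manifold is made of four \emph{Minsky blocks}, each consisting of two regular ideal octahedra. The orientable manifolds made of any number of these blocks are the \emph{fundamental shadow link complements} of Costantino and Thurston \cite{CT}. They include the complements of all octahedral fully augmented links \cite{IMP}, and every link in $S^3$ is a sublink of one whose complement is in the family \cite{Ku}. Each of their cusps has a \emph{length} $\ell\geq1$ and is either \emph{twisted} or not. Both data can be read off the gluing, see Section \ref{blocks}.

\begin{teo}\label{links}
A fundamental shadow link complement geometrically bounds if and only if, for every $\ell\geq 1$, it has an even number of twisted cusps of length $\ell$.
\end{teo}

The manifolds $M_{\mathcal T}$ associated in \cite{CFMP,S1} to orientable triangulations $\mathcal T$ have no twisted cusps. So \emph{all} of them geometrically bound, and the link of \cite{S1} is one instance.

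Theorem \ref{links} comes from a general criterion. Let $k\subset\R$ be a totally real number field. Let $q$ be an \emph{admissible} quadratic form over $k$: it has signature $(d,1)$, with $d\geq3$, and its other Galois conjugates are definite. Let $G=\SO^+(q,k)$, a discrete group for the purposes of homology, which acts on $\HH^d$. A \emph{$G$-manifold} is a hyperbolic manifold with an atlas whose transition maps lie in $G$.

\begin{defin}
A \emph{formal $G$-structure} on a smooth $d$-manifold $X$ consists, on each component, of a homomorphism $\pi_1X\to G$, an equivariant smooth map $f\colon\widetilde X\to\HH^d$, and an equivariant bundle isomorphism $\varphi\colon T\widetilde X\to f^*T\HH^d$. It is \emph{genuine} where $\varphi=df$. A \emph{formal $G$-filling} of $M$ is such an $X$ which is genuine outside a compact subset of its interior, has totally geodesic boundary isometric to $M$, and has finite-volume cusps as its ends.
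\end{defin}

Since $f$ need not be an immersion, the existence of a formal filling is a problem in bordism theory.

\begin{teo}\label{criterion}
Suppose that $d=4$ or $k\neq\Q$. A finite-volume hyperbolic $(d-1)$-manifold geometrically bounds a $G$-manifold if and only if it has a formal $G$-filling.
\end{teo}

Every arithmetic link complement has holonomy in such a group $G$, with $d=4$ and $k=\Q$. For closed manifolds we obtain a partial converse to the theorem of Long and Reid.

\begin{teo}\label{closed}
Every closed arithmetic hyperbolic $3$-manifold defined by a quadratic form over a field $k\neq\Q$ has an orientable finite cover $M_0$ such that every connected finite cover $M$ of $M_0$ has the following properties.
\begin{enumerate}
\item $M$ is the totally geodesic boundary of a compact hyperbolic $4$-manifold, possibly non-orientable.
\item $M$ is the totally geodesic boundary of a compact orientable hyperbolic $4$-manifold of even Euler characteristic if and only if $\eta(M)+b_1(M)$ is an odd integer.
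\end{enumerate}
\end{teo}

In contrast with \cite{S1}, we obtain no bound on the volume of $\cX$. We do not settle the case of odd Euler characteristic in Theorem \ref{closed}, and the method says nothing about manifolds that are not quasi-arithmetic.

In Section \ref{blocks} we describe the cusps of the fundamental shadow link complements and prove the necessity in Theorem \ref{links}. In Section \ref{ambient} we turn a formal structure into a hyperbolic manifold. The construction is in the spirit of strict hyperbolization \cite{CD}, which yields constant curvature when applied to flat cube complexes \cite{BRR}. Our main tool is instead the canonical completion of Haglund and Wise \cite{HW}. Section \ref{bordism} contains the bordism computations and the proofs of the three theorems.

\section{Hyperbolic 3-manifolds from Minsky blocks}\label{blocks}

Colour the faces of the regular ideal octahedron red and blue, like a checkerboard. The Minsky block is the double $\mathcal O_1\cup\mathcal O_2$ of the octahedron along the red faces. Its boundary consists of four thrice-punctured spheres, and it has six annular cusps. As in \cite{S1}, the red faces, blue faces and ideal vertices of the octahedron correspond to the vertices, faces and edges of a tetrahedron.

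\begin{defin}
A \emph{fundamental shadow link complement} is a manifold $M$ obtained from $n$ identical oriented blocks by pairing their boundary components with orientation-reversing isometries. Each boundary component consists of a triangle of $\mathcal O_1$ and a triangle of $\mathcal O_2$. A pairing is \emph{even} if it preserves these indices, and \emph{odd} if it exchanges them.
\end{defin}

The manifolds $M_{\mathcal T}$ are those built with even pairings only. In all cases, exchanging $\mathcal O_1$ and $\mathcal O_2$ in every block defines an orientation-reversing involution $r$ of $M$.

A cusp section of a block is the annulus $[0,1]\times\R/2\Z$, made of two unit squares whose red sides are horizontal. A cusp section of $M$ is a cycle of $\ell$ such annuli, and we call $\ell$ its \emph{length}. It is the quotient of $\R^2$ by the lattice
$$\langle(\ell,\epsilon),(0,2)\rangle,\qquad \epsilon\in\{0,1\},$$
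where $\epsilon$ is the parity of the number of odd pairings met along the cycle. The cusp is \emph{twisted} if $\epsilon=1$. The involution $r$ acts on it by $(x,y)\mapsto(x,-y)$. Each pairing is met three times in total, so
\begin{equation}\label{parity}
\#\{\text{twisted cusps}\}\equiv\#\{\text{odd pairings}\}\pmod 2.
\end{equation}

\subsection{Closing the cusps}

Let $M$ be any orientable finite-volume hyperbolic $3$-manifold. A \emph{closing} of $M$ is a compact core $M_c$ bounded by horospherical tori, together with a free orientation-reversing isometric involution $\tau$ of $\partial M_c$. If $M=\partial\cX$, the cusp sections of $\cX$ that meet $M$ are flat interval bundles \cite[Section 2]{KRR}. Exchanging the endpoints of the intervals gives a closing.

We will use twice a standard consequence of Lefschetz duality. For a compact oriented $4$-manifold $V$,
\begin{equation}\label{semichar}
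\chi(V)\equiv\sign(V)+b_0(\partial V)+b_1(\partial V)\pmod 2.
\end{equation}

\begin{prop}\label{necessity}
If a fundamental shadow link complement $M$ geometrically bounds, it has an even number of twisted cusps of each length.
\end{prop}

\begin{proof}
Let $M=\partial\cX$, with closing $\tau$. Call a reflection of a plane lattice \emph{split} if the lattice is the sum of its two eigenlattices. The linear part of a free orientation-reversing involution of a torus is split, so a torus preserved by $\tau$ is rectangular. A twisted cusp has modulus $(1+i\ell)/2$. It is square for $\ell=1$, while for $\ell\geq2$ these shapes are distinct and not rectangular. This proves the statement for $\ell\geq2$, and it remains to show that the total number of twisted cusps is even.

Glue two copies of $\cX$ along $M$ using $r$. The result is an orientable finite-volume hyperbolic $4$-manifold $\mathcal Z$ with $\chi(\mathcal Z)=2\chi(\cX)$. The closed cusps of $\cX$ appear in $\mathcal Z$ in pairs. To describe the other cusps, note that $r$ is split precisely on the untwisted cusps of $M$, and that no cusp of $M$ is hexagonal.
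\begin{enumerate}
\item Two tori exchanged by $\tau$ give a torus bundle whose monodromy is the product of the two reflections induced by $r$. This is a quarter turn if exactly one of the tori is twisted, and $\pm1$ otherwise.
\item A torus preserved by $\tau$ gives a union of two twisted interval bundles, defined by $\tau$ and $r\tau r$. If the torus is untwisted, these have the same linear part and we get the half-turn manifold. If it is twisted, their axes are perpendicular and we get the Hantzsche--Wendt manifold.
\end{enumerate}
The signature of $\mathcal Z$ is minus the sum of the $\eta$-invariants of its cusp sections \cite{LR}. These are $\pm1$ for the quarter-turn manifold and lie in $\frac23\Z$ for the other five orientable flat manifolds, see \cite{KRT}. So $\sign(\mathcal Z)$ has the parity of the number of quarter-turn cusps. The Hantzsche--Wendt manifold is the only one of the six with $b_0+b_1$ odd. By \eqref{semichar}, the cusps of these two kinds are even in number, and hence so are the twisted cusps of $M$.
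\end{proof}

\section{The ambient manifold}\label{ambient}

In this section $d=4$ or $k\ne\Q$, and $G$ may be either $\SO^+(q,k)$ or $\mathrm O^+(q,k)$. We prove the following extension theorem.

\begin{teo}\label{extension}
Let $U$ be a complete finite-volume $G$-manifold with boundary $M\sqcup E$, where $M$ is totally geodesic and $E$ is compact, smooth and locally convex. Suppose that there is a compact manifold $V$ with a formal $G$-structure which, near $\partial V$, is genuine and isomorphic to a neighbourhood of $E$ in $U$. Then $U$ embeds in a complete finite-volume $G$-manifold $\cX$ with $\partial\cX=M$. If $U$ is compact and $k\neq\Q$, then $\cX$ is compact.
\end{teo}

We first use $V$ to build finitely many polytopes, whose facets are paired with each other and with those of a polyhedral thickening of $U$. Gluing along these pairings would create singularities. Instead, we embed some of the polytopes in larger manifolds, cut them out, and attach what remains to their partners. This removes one type of facet and keeps the other types paired, so it can be repeated.

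\subsection{Face pairings}

\begin{defin}
A \emph{system} indexed by a finite set $J$ of positive integers consists of:
\begin{enumerate}
\item a complete finite-volume $G$-manifold $W$ with locally convex boundary, possibly disconnected, and a locally constant function $I\colon W\to 2^J$;
\item for each $j\in J$, a compact set $\partial_jW\subset\partial W$ and the germ of an involution $\iota_j$ of a neighbourhood of $\partial_jW$ in $W$, locally given by elements of $G$.
\end{enumerate}
We require that $\iota_j$ changes $I$ to the symmetric difference $I\triangle\{j\}$, that it preserves every $\partial_iW$ near $\partial_jW$, and that it commutes with $\iota_i$ near $\partial_iW\cap\partial_jW$. The \emph{free boundary} $\partial W\setminus\bigcup_j\partial_jW$ must lie in the part where $I=\emptyset$.
\end{defin}

For $v\in J$ let $W^v$ be the part of $W$ where $v\in I$. A \emph{completion} of $W^v$ is a system $\widehat W$ indexed by $J\setminus\{v\}$, with no free boundary, which contains $W^v$ as a closed subset with frontier in $\partial_vW$. Its data must restrict on $W^v$ to $I\setminus\{v\}$, $\partial_jW$ and $\iota_j$, for $j\neq v$.

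\begin{lemma}\label{surgery}
Given a completion, attach the closure of $\widehat W\setminus W^v$ to $W\setminus W^v$ by applying $\iota_v$ to the frontier. The result is a system $W'$ indexed by $J\setminus\{v\}$, with the same free boundary as $W$.
\end{lemma}

\begin{proof}
Let $p\in\partial_vW\setminus W^v$. A neighbourhood of $p$ in $W'$ is identified with a neighbourhood of $\iota_v(p)$ in $\widehat W$. By the axioms for $W$, this identification respects the sets $\partial_j$ and the maps $\iota_j$ for $j\neq v$. Near every other point, $W'$ coincides with $W$ or $\widehat W$. So the axioms, which are local, hold for $W'$. The gluing locus is compact, so $W'$ is complete.
\end{proof}

\subsection{The polytopes}\label{polytopes}

Give $V$ the metric pulled back by $\varphi$, and extend it slightly beyond $\partial V$ as a hyperbolic metric. Let $Z\to V$ be the flat bundle with fibre $\partial\HH^d$. For $\zeta\in Z_p$, let $\alpha(p,\zeta)\in T_pV$ be the unit vector whose image under $\varphi$ points towards $\zeta$.

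Cover $V$ by the interiors of closed balls $N_1,\dots,N_m$ of a small radius $\varepsilon$. For $I\subset\{1,\dots,m\}$ put $N_I=V\cap\bigcap_{j\in I}N_j$, so that $N_\emptyset=V$. We only consider those $I$ with $N_I\neq\emptyset$. For $I\neq\emptyset$ the set $N_I$ is convex, and the flat structure identifies all the fibres of $Z$ over it. Say that $p\in N_I$ is \emph{extremal} for $\zeta\in Z_p$ if $\langle\alpha(p,\zeta),w\rangle\leq0$ for all vectors $w$ at $p$ which point into $N_I$.

\begin{lemma}\label{extremal}
If $\varepsilon$ is small and $I\ne\emptyset$, every $\zeta$ has exactly one extremal point in $N_I$, and this point depends continuously on $\zeta$.
\end{lemma}

\begin{proof}
The map sending $p$ to the point of $N_I$ nearest to $\exp_p(\varepsilon\alpha(p,\zeta))$ has a fixed point by Brouwer's theorem, and a fixed point is extremal. Extremality is a closed condition, so continuity will follow from uniqueness.

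If some $N_j$ with $j\in I$ meets $\partial V$, then $N_I$ lies in the genuine region and develops onto a compact convex subset of $\HH^d$. An extremal point is a point where the expanding horoballs centred at $\zeta$ first touch this set. It is unique because horoballs are strictly convex.

Otherwise $N_I$ is an intersection of balls of radius $\varepsilon$. Suppose that a unit speed geodesic $\gamma\colon[0,\delta]\to N_I$, with $\delta>0$, joins two extremal points. For small $\varepsilon$, the set $N_I$ contains the ball of radius $\delta^2/10\varepsilon$ about $\gamma(\delta/2)$. Extremality then gives $\langle\alpha,\gamma'\rangle\leq-\delta/10\varepsilon$ at time $0$, and $\langle\alpha,\gamma'\rangle\geq\delta/10\varepsilon$ at time $\delta$. But $Z$ is compact, so the derivative of $\langle\alpha,\gamma'\rangle$ is bounded independently of $\varepsilon$. This is a contradiction for small $\varepsilon$.
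\end{proof}

Let $\Sigma_I$ be the set of pairs $(p,\zeta)$ such that $p$ is extremal for $\zeta$ in $N_I$, and let $\Sigma=\bigsqcup_I\Sigma_I$. For $I\neq\emptyset$, Lemma \ref{extremal} identifies $\Sigma_I$ with the sphere at infinity of a copy of $\HH^d$. A pair lies in $\Sigma_\emptyset$ when $p\in\partial V=E$ and $\alpha(p,\zeta)$ is the outward normal. Thus $\Sigma_\emptyset$ is the boundary at infinity of the manifold $U^+=U\cup E\times[0,\infty)$ obtained by following the normal geodesics.

Let $O_j\subset\Sigma$ be the open set where $p$ lies in the interior of $N_j$. Extremality depends only on the germ of $N_I$ at $p$, so
$$\iota_j(I,p,\zeta)=(I\triangle\{j\},p,\zeta)$$
is an involution of $O_j$. The sets $O_j$ cover $\Sigma$. The involutions commute on the overlaps, and they are the identity in the coordinate $\zeta$.

A hyperplane $u^\perp$ with $u\in k^{d+1}$ is called \emph{rational}, and \emph{anisotropic} if $q$ is anisotropic on $u^\perp$. Anisotropic hyperplanes have compact image in every arithmetic quotient. They are dense as soon as one exists, because $G$ is dense in $\SO^+(d,1)$. If $k\neq\Q$, every rational hyperplane is anisotropic. If $k=\Q$ and $d=4$, then $q\cong q_3\oplus\langle a,-a\rangle$ for every rational $a>0$, with $q_3$ a fixed positive definite ternary form. By Hilbert reciprocity $q_3$ is anisotropic over some $\Q_p$. Choosing $a$ so that $-a\det q_3$ is a square in $\Q_p$ makes $q_3\oplus\langle-a\rangle$ anisotropic.

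\begin{lemma}\label{discs}
The manifold $\Sigma$ is covered by the interiors of finitely many arbitrarily small closed round discs, which span anisotropic hyperplanes and have \emph{types} in $\{1,\dots,m\}$, with the following property. If $D$ has type $j$ and $D'$ is a disc of the family which meets or equals $D$, then $D'\subset O_j$, and $\iota_j(D')$ is a disc of the family with the same type as $D'$.
\end{lemma}

\begin{proof}
Choose closed balls $N'_j\subset\operatorname{int}N_j$ whose interiors still cover $V$. Given a point $(I,p,\zeta)$, let $J_p=\{j: p\in N'_j\}$ and choose $i$ with $p\in\operatorname{int}N_i'$. Take a disc around the point whose projection to $V$ lies in $N'_i$, lies in $\operatorname{int}N_j$ for all $j\in J_p$, and misses $N'_j$ for all $j\notin J_p$. Give the type $i$ to all discs in its orbit under the involutions $\iota_j$, $j\in J_p$. Finitely many such orbits cover $\Sigma$. After shrinking them slightly, no two have a disc in common. If $D'$ meets a disc of type $j$, its projection meets $N'_j$, so $\iota_j$ is one of the involutions that define its orbit.
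\end{proof}

Remove from $U^+$ and from the copies of $\HH^d$ the open half-spaces spanned by these discs. If the discs are small, we are left with a manifold $W_\emptyset$, which is the union of $U$ and a compact set, and with a compact polytope $W_I$ for each $I\neq\emptyset$. Let $W=\bigsqcup W_I$, and let $\partial_jW$ be the set of points lying on a hyperplane of type $j$. Two of the closed half-spaces meet only if their discs do. By Lemma \ref{discs}, the maps $\iota_j$ therefore extend to isometries near $\partial_jW$. They make $W$ \emph{a system with free boundary $M$}.

\subsection{Hyperplane arrangements}

We will find completions using the cube complex dual to a family of hyperplanes \cite{Sa}. The next two lemmas are versions of results of Hruska and Wise \cite{HrW} and of Bergeron, Haglund and Wise \cite{BHW}. We prove them in the form that we need.

Assume that $q$ has coefficients in the ring of integers $R_k$, and let $\Gamma_0=\SO^+(q,R_k)$. An \emph{arrangement} $\cH$ is a finite union of $\Gamma_0$-orbits of rational hyperplanes. It is locally finite. When we consider a cusp $\kappa$ of $\Gamma_0$, we place it at infinity in the upper half-space. Its stabiliser is cocompact on horospheres. Hence the vertical hyperplanes of $\cH$ form finitely many periodic parallel families, and the others are hemispheres of bounded radius. By adding orbits, we always arrange that:
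\begin{enumerate}
\item[(A1)] at each cusp, the normals of the vertical hyperplanes span $\R^{d-1}$;
\item[(A2)] $\cH$ contains the facet hyperplanes of a compact polytope, and the translates of its interior cover the complement of a family of disjoint cusp horoballs.
\end{enumerate}

Fix a generic point $o\in\HH^d$. A \emph{vertex} is a choice of one open side of each $h\in\cH$, such that any two chosen sides meet and all but finitely many contain $o$. For example, every chamber of $\cH$ defines a vertex. We say that $h$ is \emph{adjacent} to the vertex $x$ if changing the choice at $h$ gives a vertex $x^h$. These changes make the set $C$ of vertices a connected graph \cite{Sa}. Two hyperplanes \emph{cross} if they meet transversally. Pairwise crossing hyperplanes adjacent to $x$ can be changed independently, and the resulting vertices form a \emph{cube}.

Let $C_\kappa$ be the set of vertices which choose the side containing $\kappa$ for every non-vertical hyperplane. Such a vertex amounts to the choice of one slab in each of the $n=n(\kappa)$ parallel families, so $C_\kappa\cong\Z^n$. It is adjacent to the $2n$ hyperplanes bounding its slabs. We call it \emph{far} if it is adjacent to no others. A far vertex belongs to only one $C_\kappa$, because two parallel vertical hyperplanes have only the point $\kappa$ in common. All vertices of $C$ which are not far are \emph{near}.

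\begin{lemma}\label{cubes}
The graph $C$ is locally finite, vertex stabilisers in $\Gamma_0$ are finite, and there are finitely many $\Gamma_0$-orbits of near vertices.
\end{lemma}

\begin{proof}
Suppose that infinitely many hyperplanes $h_i$ are adjacent to $x$. Along a subsequence, their rejected sides $A_i$ shrink to a point $\zeta\in\partial\HH^d$. We show that $A_i$ is eventually contained in another rejected side, which contradicts adjacency. If $\zeta$ is not a cusp, then by (A2) the ray from $o$ to $\zeta$ crosses infinitely many hyperplanes. One of them has its rejected side facing $\zeta$, and that side contains $A_i$ for large $i$. If $\zeta$ is a cusp, then $A_i$ is a distant vertical half-space or a distant half-ball of bounded radius. By (A1) it lies inside another rejected vertical half-space. So $C$ is locally finite. It is connected and a compact chamber has finite stabiliser, so all stabilisers are finite.

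Next, there is a constant $R$ such that, for each vertex $x$, some point $p$ lies within distance $R$ of all the chosen sides (compare \cite{CDV}). Indeed, let $A$ be a chosen side farthest from $o$, and let $p\in\overline A$ be nearest to $o$. Let $A'$ be another chosen side, with nearest point $p'$, and let $z\in A\cap A'$. The segment $[o,z]$ passes uniformly close to $p'$ and to $p$, and $d(o,p')\leq d(o,p)$. So $p$ is uniformly close to $[p',z]\subset\overline{A'}$.

Choose invariant cusp horoballs whose $R$-neighbourhoods meet only vertical hyperplanes. The vertices for which $p$ lies outside these horoballs form finitely many orbits. Every other vertex lies in some $C_\kappa$. If $x\in C_\kappa$ is adjacent to a hemisphere, the half-ball below it meets all the chosen vertical sides. Its centre is then at bounded Euclidean distance from all the slabs of $x$. There are finitely many such $x$ up to the stabiliser of $\kappa$.
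\end{proof}

\begin{lemma}\label{deep}
There is a finite-index subgroup of $\Gamma_0$ all of whose finite-index subgroups $\Gamma$ have the following properties.
\begin{enumerate}
\item $\Gamma$ is torsion-free, so it acts freely on $C$, and its cusp stabilisers $\Gamma_\kappa$ consist of translations.
\item Two distinct near vertices of a cube are not $\Gamma$-equivalent.
\item Let $h,h'$ be adjacent to the same vertex and let $\gamma\in\Gamma$. If $\gamma h'$ crosses $h$, then $h'$ crosses $h$. If $\gamma h'=h$, then $h'=h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a principal congruence subgroup of large level. Property (1) is standard, and (2) excludes finitely many conjugacy classes by Lemma \ref{cubes}.

For (3), choose integral normals $\pm u$ for the hyperplanes in a $\Gamma_0$-invariant way, and let $b$ be the bilinear form of $q$. On crossing or equal pairs, $b(u,u')$ is bounded at every real place, so it takes finitely many values. By Lemma \ref{cubes} there are finitely many orbits of non-crossing pairs adjacent to a common vertex, and these contribute finitely many more values. Choose the level so that all these values remain distinct, and so that $u'\not\equiv\pm u$ when $h\neq h'$ is one of these non-crossing pairs. If $\gamma h'$ crosses or equals $h$, then $\gamma u'\equiv u'$ forces $b(u,\gamma u')=b(u,u')$. Since crossing means $b(u,u')^2<q(u)q(u')$, both claims follow.
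\end{proof}

We call such a subgroup \emph{deep} for $\cH$. The \emph{label} of a hyperplane is its $\Gamma$-orbit.

\subsection{Combinatorial models}

\begin{defin}
Let $F\subset J$. A \emph{model} over $(\cH,\Gamma)$, indexed by $J$ and with \emph{frozen} indices $F$, is a $\Gamma$-set $Y$ with an equivariant finite-to-one map $\pi\colon Y\to C$ and an invariant function $I\colon Y\to 2^J$ satisfying $I\supset F$. For every $y$ and every $h$ adjacent to $\pi y$ there is moreover a \emph{move} $y\mapsto yh$, with a \emph{type} in $\{0\}\cup J$. Moves and types are equivariant, and the following hold.
\begin{enumerate}
\item[(M1)] A move of type $0$ replaces $\pi y$ by $(\pi y)^h$ and preserves $I$. A move of type $j\in J$ occurs only along an anisotropic $h$, and preserves $\pi y$. It changes $I$ to $I\triangle\{j\}$ if $j\notin F$, and fixes $y$ if $j\in F$. In all cases the move along $h$ at $yh$ has the same type and returns to $y$.
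\item[(M2)] If $h,h'$ cross and are adjacent to $\pi y$, then $h$ has the same type at $y$ and at $yh'$, and $yhh'=yh'h$. If $h$ and $h'$ have the same non-zero type, then $yh=yh'$.
\end{enumerate}
\end{defin}

We write $Y^v$ for the part where $v\in I$, made into a model by freezing $v$.

The \emph{realisation} $|Y|$ is built as follows. Take a copy of the closed chamber $\pi y$ for each $y$ such that $\pi y$ is a chamber, glue these copies along the moves of type $0$, and divide by $\Gamma$. Consider a point $p$ in the copy indexed by $y$. The hyperplanes through $p$ cross pairwise and are adjacent to $\pi y$, so their moves commute. Hence, near $p$, the space $|Y|$ is the convex cone bounded by those which have non-zero type at $y$. We put $p$ in $\partial_j|Y|$ if one of them has type $j$, and for $j\notin F$ we use its move to define $\iota_j$ near $p$. By (M2) this is well defined and satisfies the axioms of a system, except that frozen types have no pairing. The map $|Y|\to\HH^d/\Gamma$ is proper with bounded fibres. So $|Y|$ is complete and has finite volume, and the sets $\partial_j|Y|$ are compact by (M1).

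Two operations change a model without changing its realisation.
\begin{enumerate}
\item \emph{Refinement} to $\cH'\supset\cH$. Take the pairs $(y,x')$, where $x'$ is a vertex for $\cH'$ restricting to $\pi y$. Moves along hyperplanes of $\cH$ are inherited. Moves along the new hyperplanes have type $0$ and affect only $x'$.
\item \emph{Induction} to a torsion-free $\Gamma'\supset\Gamma$ preserving the arrangement. Take $\Gamma'\times_\Gamma Y$.
\end{enumerate}

A \emph{completion} of $Y^v$ is a model $\widehat Y\supset Y^v$ over $(\cH,\Gamma)$, indexed by $J\setminus\{v\}$ and with frozen indices $F\setminus\{v\}$. It must extend the action, the maps $\pi$ and $I\setminus\{v\}$, and the moves of type other than $v$. The moves of type $v$ must be replaced by moves of type $0$, in such a way that
\begin{equation}\label{leave}
yh_1\cdots h_i\notin Y^v\quad\text{if $i\geq1$ and $h_1,\dots,h_i$ cross pairwise and had type $v$ at $y$.}
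\end{equation}
By the local description above, $|\widehat Y|$ is then a completion of $|Y^v|$. Completions are preserved by refinement, by induction, and by passing to the part where $I$ contains a given index.

The following lemma is the canonical completion of \cite{HW}, adapted to pairings and cusps.

\begin{lemma}\label{completion}
If $\Gamma$ is deep for $\cH$, every model $Y=Y^v$ with $F=\{v\}$ has a completion.
\end{lemma}

\begin{proof}
\emph{Step 1.} Call $y$ near or far according to $\pi y$. We find a quotient map $y\mapsto\bar y$ onto a finite set $\overline Y$, constant on $\Gamma$-orbits and preserving $I$, such that:
\begin{enumerate}
\item[(i)] moves with the same label at equivalent elements have the same type and equivalent results;
\item[(ii)] each class has an element at which all the labels occurring in the class occur;
\item[(iii)] equivalent near elements are $\Gamma$-equivalent, and every $y$ is determined by $(\bar y,\pi y)$.
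\end{enumerate}
If there are no cusps, $\overline Y=Y/\Gamma$ works, by Lemmas \ref{cubes} and \ref{deep}.

At a cusp $\kappa$, all moves along vertical hyperplanes have type $0$. They define an action of $\Z^n$ on $Y_\kappa=\pi^{-1}(C_\kappa)$, covering the translations of $C_\kappa$. We view $\Gamma_\kappa$ as a subgroup of $\Z^n$. Then $Y_\kappa/\Gamma_\kappa$ is a finite union of orbits $\Z^n/A$, with $A$ of finite index in $\Gamma_\kappa$. Choose $L\geq1$ so divisible that, for all $\kappa$ and $A$, translations in $L\Z^n$ preserve the labels of vertical hyperplanes, $L\Z^n\cap\Gamma_\kappa\subset A$, and the finitely many near points of $\Z^n/\Gamma_\kappa$ remain distinct modulo $L$. It follows that
\begin{center}
$(*)$\quad if $y$ and $y+Lz$ are both near, or lie over $\Gamma_\kappa$-equivalent vertices,\\ then they are $\Gamma_\kappa$-equivalent.
\end{center}
Let $\overline Y$ be the quotient by the equivalence relation generated by $\Gamma$ and by the actions of $L\Z^n$ on all the sets $Y_\kappa$. It is finite by Lemma \ref{cubes}.

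A far element lies in only one $Y_\kappa$, so consecutive translations through far elements can be combined into one. By $(*)$, equivalent near elements are therefore $\Gamma$-equivalent. If a class contains near elements, each of its far elements is an $L\Z^n$-translate of a near one, and its moves are translates of vertical moves at that near element. Otherwise the class has the form $\Gamma(y+L\Z^n)$. This gives (i) and (ii).

Finally let $y,y'$ be equivalent, with $\pi y=\pi y'$. If they are near, they are equal because $\Gamma$ acts freely on $C$. If they are far and some $y+Lz$ is near, apply this to $y+Lz$ and $y'+Lz$. In the remaining case $y'=\gamma(y+Lz)$ with $\gamma\in\Gamma_\kappa$, and $(*)$ gives $y=y'$ again.

\emph{Step 2.} For $z\in\overline Y$ and a label $s$, define $zs$ and its type by (i), provided that $s$ occurs in the class $z$ with type other than $v$. If $s$ does not occur, or occurs with type $v$, put $zs=z$ with type $0$.

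Let $s,s'$ be the labels of two crossing hyperplanes. If both occur in $z$, they occur at a single element by (ii), along hyperplanes which cross by Lemma \ref{deep}. The identities of (M2) for $s,s'$ at $z$ then follow from those in $Y$. In particular, both labels still occur after either move. As moves are involutions, it follows that if $s'$ does not occur in $z$, it does not occur in $zs$ either. In that case the identities hold trivially.

Now let $\widehat Y=\overline Y\times C$, with $\Gamma$ acting on the second factor. If $h$ is adjacent to $x$ and has label $s$, give the move along $h$ at $(z,x)$ the type of $s$ at $z$, and put
$$(z,x)h=\begin{cases}(zs,x^h)&\text{if this type is }0,\\ (zs,x)&\text{otherwise.}\end{cases}$$
This is a model by the previous paragraph. By (iii), the map $y\mapsto(\bar y,\pi y)$ embeds $Y$ in it. The element in \eqref{leave} is $(\bar y,x)$, where $x\ne\pi y$ lies in a cube with $\pi y$. Both vertices are near, being adjacent to the anisotropic hyperplane $h_1$. So \eqref{leave} follows from (iii) and Lemma \ref{deep}.
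\end{proof}

\begin{lemma}\label{modelsurgery}
Let $Y$ be a model in which $v$ is not frozen, and let $\widehat Y$ be a completion of $Y^v$. Put $Y'=(Y\setminus Y^v)\sqcup(\widehat Y\setminus Y^v)$. Whenever a move of type $v$ along $h$ joins $y_0\notin Y^v$ to $y_1\in Y^v$, join $y_0$ instead to the element $y_1h$ of $\widehat Y$, by a move of type $0$. Then $Y'$ is a model, and $|Y'|$ is obtained from $|Y|$ and $|\widehat Y|$ as in Lemma \ref{surgery}.
\end{lemma}

\begin{proof}
Axiom (M1) is clear. For (M2), consider the orbits of the moves along two crossing hyperplanes $h,h'$. The orbits which did not involve type $v$ are unchanged or deleted entirely. So let $h$ have type $v$ at $y_1\in Y^v$, and let $Q$ be the orbit of $y_1$ in $\widehat Y$. By \eqref{leave}, the set $Q\cap Y^v$ is $\{y_1\}$ if $h'$ had type $v$, and $\{y_1,y_1h'\}$ otherwise. In $Y'$ this set is replaced by its image under the old move along $h$. By (M2) for $Y$, the new orbit is isomorphic to $Q$, with the same types. This proves (M2). The two spaces in the last claim are made of the same chambers, glued and paired in the same way.
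\end{proof}

\subsection{Removing the facets}

\begin{proof}[Proof of Theorem \ref{extension}]
Trivialise the flat bundle over each ball $N_w$. Let $g_{wv}\in G$ be the transition from $N_v$ to $N_w$, when $N_{\{v,w\}}\neq\emptyset$. These elements commensurate $\Gamma_0$. For $w=1,\dots,m$, in this order, choose an arrangement $\cH_w$ which contains the hyperplanes of all discs in the spheres $\Sigma_I$ with $w\in I$, and contains $g_{wv}\cH_v$ for all $v<w$. Then, for $v=m,\dots,1$, choose $\Gamma_v$ deep for $\cH_v$ and such that $g_{wv}\Gamma_vg_{wv}^{-1}\subset\Gamma_w$ for all $w>v$.

For $v<w$, a model over $(\cH_v,\Gamma_v)$ can now be moved by $g_{wv}$, refined and induced to give a model over $(\cH_w,\Gamma_w)$. Call this operation $T_{wv}$. We have $T_{w'w}T_{wv}=T_{w'v}$ whenever $v<w<w'$ and $N_{\{v,w,w'\}}\neq\emptyset$.

We claim that for every $v=1,\dots,m+1$ there is a system $W$ indexed by $\{v,\dots,m\}$, with free boundary $M$, such that:
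\begin{enumerate}
\item $U$ lies in the part where $I=\emptyset$, and only sets $I$ with $N_I\neq\emptyset$ occur;
\item for each $w\geq v$, the part $W^w$ is the realisation of a model $Y_w$ over $(\cH_w,\Gamma_w)$ with $F=\{w\}$;
\item for $w<w'$ there are identifications $(Y_{w'})^w=T_{w'w}\big((Y_w)^{w'}\big)$. They realise the identity of $W^w\cap W^{w'}$, and are transitive where $I$ contains three indices.
\end{enumerate}

For $v=1$ take the system of Section \ref{polytopes}. For $I\ni w$, consider the pairs $(I,x)$ where $x$ is a vertex for $\cH_w$ that rejects all the half-spaces removed to form $W_I$. There are finitely many, since all but finitely many hyperplanes of $\cH_w$ lie inside one of these half-spaces. Let $h$ be adjacent to $x$. If $h$ spans a disc $D\subset\Sigma_I$ of type $j$, the move along $h$ has type $j$, and for $j\neq w$ it leads to $(I\triangle\{j\},x)$. Otherwise it has type $0$ and leads to $(I,x^h)$.

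The pair $(I\triangle\{j\},x)$ is allowed. Indeed, the discs meeting $D$ are the same in the two spheres, by Lemma \ref{discs}. A half-space disjoint from that of $D$ is rejected by $x^h$, and hence by $x$. Axiom (M2) also follows from Lemma \ref{discs}. Let $Y_w$ be the product of $\Gamma_w$ with this finite set, with $\pi(\gamma,I,x)=\gamma x$. Conditions (1)--(3) hold by construction.

To pass from $v$ to $v+1$, take a completion $\widehat Y$ of $Y_v$, given by Lemma \ref{completion}, and apply Lemma \ref{surgery} to $W$ and $|\widehat Y|$. For $w>v$, condition (3) shows that $T_{wv}(\widehat Y^w)$ is a completion of $(Y_w)^v$. Both are empty if $N_{\{v,w\}}=\emptyset$. Lemma \ref{modelsurgery} then gives the new model $Y_w$. The construction in that lemma commutes with refinement, induction and passing to parts. Together with $T_{w'w}T_{wv}=T_{w'v}$, this shows that (3) persists.

For $v=m+1$ the system has no indices, so it is a complete finite-volume $G$-manifold with boundary $M$. If $k\ne\Q$, all the pieces attached to $U$ are compact.
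\end{proof}

\begin{oss}
Taking $M=\emptyset$ and $V=U$ shows that every compact $G$-manifold with smooth convex boundary embeds in a complete finite-volume $G$-manifold without boundary. No integrality of the holonomy is needed.
\end{oss}

\section{The boundary manifold as a bordism class}\label{bordism}

Unless otherwise stated, from now on $d=4$ and $G=\SO^+(q,k)$. We take $q$ diagonal, with the negative coefficient last. Let $K\cong(\Z/2)^2$ be the group of even sign changes of the first three coordinates.

A flat $\HH^4$-bundle determines a vector bundle $\xi=f^*T\HH^4$ of rank four. The bundle $\xi\oplus\R$ is flat, so $p_1(\xi)$ is rationally zero. For a subgroup $H$ of $G$, let $\Omega(H)$ be the bordism group of closed $3$-manifolds $E$ with a map to $BH$ and a stable isomorphism $\psi\colon\R\oplus TE\to\xi$. On a boundary, $\R$ stands for the outward normal. Since $E$ has dimension three, we can and do take $\psi$ to be an actual isomorphism. Every closed co-oriented hypersurface of a $G$-manifold has a class $[E]\in\Omega(G)$, which changes sign with the co-orientation.

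Suppose that $E$ bounds a compact oriented manifold $V$ over $BG$. We define two integers:
$$e(V)=\chi(V)-\langle e(\xi),[V]\rangle,\qquad p(V)=\langle p_1(TV-\xi),[V]\rangle.$$
The Euler class is taken relative to the outward normal, and the Pontryagin class relative to $\psi$. We say that $V$ is \emph{$\xi$-spin} if $\psi$ extends over the relative $2$-skeleton. If $N\geq1$ copies of $E$ bound some $V$ over $BG$, we put
$$\eta(E)=\frac1N\Big(\frac{p(V)}3-\sign(V)\Big).$$
By the signature theorem and Novikov additivity, this does not depend on $N$ or $V$, and modulo $\Z$ it depends only on $[E]$. For a closed totally geodesic $E$ it is the usual $\eta$-invariant, by the Atiyah--Patodi--Singer formula as used in \cite{LR}. Finally, $\eta(E)=0$ if a hyperbolic neighbourhood of $E$ has an orientation-reversing isometry preserving $E$ and its sides. To see this, glue two copies of $V$ by that isometry and apply the signature theorem.

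\begin{lemma}\label{obstruction}
\begin{enumerate}
\item If $V$ is $\xi$-spin, then $p(V)\equiv2e(V)\pmod4$.
\item If $E$ bounds a $\xi$-spin $V$ and $12$ divides $p(V)$, then $[E]=0$ in $\Omega(G)$.
\item If $[E]=0$, then $E$ bounds some $V$ over which $\psi$ extends to an isomorphism $TV\cong\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $V$ connected. If it is $\xi$-spin, then $\psi$ extends outside a ball, because $\pi_2\SO(4)=0$. The last obstruction lies in $\pi_3\SO(4)$, which $(e,p)$ identifies with the lattice $\{p\equiv2e\bmod4\}$. Its stable image is $\pm p/2$. This proves (1).

Hitchin \cite{Hi} constructed a free quotient of a K3 surface by $(\Z/2)^2$. It has signature $-4$, and its bundle $\Lambda^+$ is flat with holonomy $K$. Since $w_2(\Lambda^+)$ equals $w_2$ of the tangent bundle, this manifold is $\xi$-spin over $BK$. Connected sum with it changes $p(V)$ by $\pm12$, which proves (2).

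In (3) we have $p(V)=0$, so $e(V)$ is even. Connected sums with $S^2\times S^2$ or $S^1\times S^3$ make it zero.
\end{proof}

\begin{lemma}\label{dilation}
Let $k=\Q$. Let $A\cong\Q^3$ be the group of translations of $G$ at a cusp, and let $H\subset G$ be a finite group of linear rotations at that cusp. A class in $\Omega(A\rtimes H)$ and its projection to $\Omega(H)$ become equal in a subgroup of $G$ fixing the cusp.
\end{lemma}

\begin{proof}
The dilation $\lambda$ by the factor $2$ belongs to $G$. It acts on the rational vector space $H_i(A;\Z)=\Lambda^iA$ by $2^i$, for $i>0$. Hence the projection $A\rtimes(H\times\langle\lambda\rangle)\to H\times\langle\lambda\rangle$ is a homology isomorphism. The bundle $\xi$ is pulled back along it, so it induces an isomorphism on $\Omega$.
\end{proof}

Let $\tau$ be a closing of a cusped $3$-manifold $M$. We associate to it a manifold $U_\tau$ with convex boundary. Consider the hyperbolic end $M\times[0,\infty)$ with geodesic boundary $M$. In upper half-space coordinates with height $t$, its part over a cusp $T\times[1,\infty)$ is
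$$T\times\{(u,t): u\geq0,\ t>0,\ u^2+t^2\geq1\}.$$
The equidistant collars of $M$ are given there by $t\geq cu$, with $c>0$. Fix a \emph{width} $w>1$ for each $\tau$-orbit of cusps. Choose a smooth function $\beta$ on $[0,w]$, positive for $u>0$, equal to $u$ on $[0,1]$ and constant near $w$. Keep the collar over $M_c$, and over each cusp take the region $u\leq w$, $t\geq c\beta(u)$. Gluing the faces $u=w$ by $\tau$ gives a complete finite-volume hyperbolic manifold $U_\tau$. Its boundary consists of $M$ and a closed hypersurface $E_\tau\cong M_c/\tau$. This hypersurface is locally convex when $1+c^2(\beta\beta''+\beta'^2)>0$, which holds for small $c$.

\begin{proof}[Proof of Theorem \ref{criterion}]
A $G$-manifold bounded by $M$ is a formal filling. Conversely, let $X$ be a formal filling. If $k\neq\Q$, in any dimension, $G$ has no parabolic elements and $X$ is compact. Attach an equidistant collar $U$ to $X$ along $M$, and apply Theorem \ref{extension} with $V=X\cup U$.

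Now let $k=\Q$ and $d=4$. A small neighbourhood of $M$ and of the ends of $X$ is bounded by a closed hypersurface $E'$, and the rest of $X$ shows that $[E']=0$. The cusps of $X$ which meet $M$ define a closing $\tau$ and some widths. Increase these widths beyond $1$, by lengths of translations in $G$ orthogonal to $M$. Let $U$ be the disjoint union of the resulting $G$-manifold $U_\tau$ and the closed cusps of $X$, and write $\partial U=M\sqcup E$.

The structures of $E$ and $E'$ differ only by the translations inserted across the cusp tori. So $[E]-[E']$ is a sum of classes of $3$-tori in groups $\Omega(A)$, each projecting to zero in $\Omega(\{1\})$. By Lemma \ref{dilation} we have $[E]=0$. Lemma \ref{obstruction} gives a formal $G$-structure on a manifold $V$ bounded by $E$. After a homotopy it agrees with that of $U$ near $E$, and Theorem \ref{extension} applies.
\end{proof}

\subsection{Link complements}

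In this subsection $G=\SO^+(4,1;\Q)$. In the upper half-space over $\R^3\ni(x,y,u)$, it contains all even products of reflections in planes and spheres with rational equations. Place the octahedron in the hyperplane $u=0$, with vertices $\infty,0,1,i,1+i,(1+i)/2$. Its faces and its mirrors of symmetry have rational equations. So every fundamental shadow link complement has holonomy in $G$. We conjugate $K$ so that it acts by sign changes of $(x,y,u)$, and put $P=\Q^3\rtimes K$.

\begin{lemma}\label{parabolic}
If $[E]\in\Omega(G)$ comes from $\Omega(P)$ and $\eta(E)\in\Z$, then $[E]=0$.
\end{lemma}

\begin{proof}
We may assume that $E$ has holonomy in $P$. We first show that $E$ bounds a $\xi$-spin manifold whose holonomy fixes $\infty$. By Lemma \ref{dilation} we may further assume that the holonomy lies in $K$, and hence in the tetrahedral group $A_4\subset\SO(3,\Q)$.

The class of $E$ in $H_3(A_4)=\Z/6$ has order at most two. Modulo $\Z$ and up to sign, $3\eta(E)$ is the value on this class of $p_1(\xi)\in H^4(A_4;\Z)=\mathrm{Hom}(H_3(A_4),\Q/\Z)$. On a subgroup of order two, $p_1(\xi)$ reduces to $w_2(\xi)^2\neq0$. So $p_1(\xi)$ detects the element of order two, and the class of $E$ in $H_3(A_4)$ is zero.

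Consider the spectral sequence for $\xi$-spin bordism over $BA_4$ \cite{Te}. Its other terms of total degree three are $H_1(A_4;\Z/2)=0$ and $H_2(A_4;\Z/2)=\Z/2$. The differential $d_2$ on the latter is the evaluation of $w_2(\xi)\ne0$, so it is injective. Hence $E$ bounds a $\xi$-spin manifold $V$ as claimed. The number $p(V)$ is even, and it is divisible by $3$ because $\eta(E)\in\Z$.

By Lemma \ref{obstruction}, it now suffices to find a closed $\xi$-spin manifold $X$ with $\sign(X)\equiv2\pmod 4$. Ratcliffe and Tschantz \cite{RT} constructed orientable cusped hyperbolic $4$-manifolds with $\chi=1$, whose groups lie in the level two congruence subgroup of $\mathrm O^+(4,1;\Z)$. The cusp groups of that subgroup are generated by the reflections in the faces of a cube, whose normals are rational unit vectors. So each cusp group of such a manifold is conjugate into $P$. Its section is a torus, a half-turn manifold or a Hantzsche--Wendt manifold. Each of these has an orientation-reversing isometry, so $\eta=0$.

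Cap off the cusp sections by the first part of the proof, to obtain a closed $\xi$-spin manifold $X$. The vector field pointing to the cusp extends over each cap as a non-vanishing section of $\xi$. Thus $\xi$ has Euler number $1$, and
$$3\sign(X)=p(X)\equiv2(\chi(X)-1)\pmod4.$$
So $\sign(X)$ is even. Then $\chi(X)$ is even, and $\sign(X)\equiv2\pmod4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{links}]
Necessity is Proposition \ref{necessity}. Suppose now that the twisted cusps of $M$ can be grouped in pairs of equal length. Define $\tau$ by $(x,y)\mapsto(x,-y)$ between paired cusps, and by $(x,y)\mapsto(x+\ell/2,-y)$ on each untwisted cusp. With rational widths, $U_\tau$ is a $G$-manifold. The involution $r$ commutes with $\tau$, so it extends to $U_\tau$. Hence $\eta(E_\tau)=0$ as soon as it is defined. We show that $[E_\tau]$ comes from $\Omega(P)$. Lemmas \ref{parabolic} and \ref{obstruction} and Theorem \ref{extension} then finish the proof.

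On the cusps, use the charts in which the squares are standard and the red lines are horizontal. Their transition maps lie in $P$, so $M_c$ has a class $[M]$ in the relative bordism group $\Omega(G,P)$. The part of $E_\tau$ outside $M_c$ also has transition maps in $P$, so $[E_\tau]$ maps to $[M]$. By exactness, it is enough to prove that $[M]=0$.

The class $[M]$ is defined for every pairing of the $n$ blocks, connected or not. We compare these classes by cutting and pasting, as in \cite{KKNO}. Cutting along a co-oriented surface and regluing by an automorphism $h$ changes the class by an element $\delta(h)$ represented by the mapping torus of $h$. This element does not depend on the rest of the manifold, so $\delta$ is a homomorphism. We use two instances.
\begin{enumerate}
\item Alter one pairing by an orientation-preserving isometry of the thrice-punctured sphere. These form the group $\mathfrak S_3$, and the transpositions are the elements that exchange the two triangles. So the class is unchanged if the parity of the pairing is unchanged. Otherwise it changes by a fixed element $a$ with $2a=0$.
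\item Exchange the partners in two pairings, using an involution of the two spheres which preserves the indices of the triangles. All these involutions are conjugate, so the class changes by a fixed element $b$. The number of odd pairings is unchanged.
\end{enumerate}

Let $M_1$ be the manifold made of one block as follows. Number the vertices of the tetrahedron from $1$ to $4$. Pair the faces $123$ and $124$ by the transposition $(34)$, and the faces $134$ and $234$ by $(12)$, both evenly. Applying (2) to $M_1$ gives even pairings with a different matching of the four faces. A rotation of order three of the block carries this matching back to that of $M_1$. By (1) the class is then $[M_1]$ again, so $b=0$.

Our manifold $M$ has an even number of odd pairings, by \eqref{parity}. Operations (2) and (1) turn it into $n$ disjoint copies of $M_1$, with an even number of changes of parity. Therefore $[M]=n[M_1]$.

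The rotation $(13)(24)$ induces an isometry of $M_1$. Composing it with $r$ gives an orientation-reversing involution $\theta$. It exchanges the two octahedra, preserves no red face, and exchanges the two blue thrice-punctured spheres. So $\theta$ is free. In the cusp charts it has the form $(x,y)\mapsto\pm(x,-y)+c$ with $c\in\Z^2$, and together with $u\mapsto-u$ this is an element of $P$. The twisted interval bundle over $M_1/\theta$ now shows that $[M_1]=0$.
\end{proof}

\subsection{Closed manifolds}

\begin{proof}[Proof of Theorem \ref{closed}]
The given manifold is commensurable with $M_1=\HH^3/\Gamma$, where $\Gamma$ is a torsion-free principal congruence subgroup of $\SO^+(q_0,R_k)$ and $q_0$ is diagonal. Put $q=\langle1\rangle\oplus q_0$. Conjugation by $\mathrm{diag}(-1,-1,1,1,1)\in G$ preserves $\Gamma$ and reverses the orientation of $M_1$. So the image of $H_3(M_1)$ in $H_3(G)$ is killed by $2$. The other two terms of degree three in the spectral sequence for $\xi$-spin bordism are also killed by $2$. Hence eight copies of any finite cover of $M_1$ bound a $\xi$-spin manifold.

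Closed hyperbolic $3$-manifold groups are good in the sense of Serre \cite{AFW}, so every cohomology class of positive degree with coefficients in $\Z/2$ dies in a finite cover. Choose covers $M_3\to M_2\to M_1$, each inducing zero on $H_1(\,\cdot\,;\Z/2)$ and $H_2(\,\cdot\,;\Z/2)$. Let $M_0$ be a common cover of $M_3$ and of the given manifold, whose degree over $M_3$ is divisible by $16$.

Let $M$ cover $M_0$, with degree $16j$ over $M_3$. Fix a framing of $M_1$ and lift it to all covers. It also trivialises $\xi$ over $M_1$. The class $[M]-16j[M_3]\in\Omega_3^{\rm spin}(M_3)$ has zero image in $H_3(M_3)$. Each of the two covering maps lowers its filtration, so it vanishes in $\Omega_3^{\rm spin}(M_1)$. Thus $M$ bounds a $\xi$-spin manifold $V$, made of a bordism over $M_1$ and of $2j$ copies of a manifold bounded by $8M_3$. The normal section of $\xi$ extends over the first part, so the relative Euler number of $\xi$ on $V$ is even. By \eqref{semichar},
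$$e(V)\equiv\chi(V)\equiv\sign(V)+1+b_1(M)\pmod2.$$

Suppose that $\eta(M)+b_1(M)$ is an odd integer. Since $p(V)=3(\eta(M)+\sign(V))$ is even, we have $\sign(V)\equiv\eta(M)\pmod 2$. So $e(V)$ is even, and $12$ divides $p(V)$. By Lemma \ref{obstruction} and Theorem \ref{extension}, applied to a collar of $M$, the manifold $M$ geometrically bounds a compact $\cX$. On the other hand, every compact orientable $\cX$ with geodesic boundary $M$ has $\sign(\cX)=-\eta(M)$ \cite{LR}. By \eqref{semichar} it satisfies $\chi(\cX)\equiv\eta(M)+1+b_1(M)\pmod2$. This proves both directions of (2).

For (1) we use the group $\mathrm O^+(q,k)$. Give $\R P^4$ the holonomy of a reflection. Then $\xi$ is isomorphic to the tangent bundle outside a ball, and has Euler number zero. Connected sums with $\R P^4$ and with $S^2\times S^2$ change $e(V)$ by $-1$ and $+2$. So we can make $V$ connected and non-orientable, with $e(V)=0$. The last obstruction to $TV\cong\xi$ now lies in the coinvariants of $\pi_3\SO(4)$ under $(e,p)\mapsto(e,-p)$. This involution exchanges the basis vectors $(1,\pm2)$, so $e$ identifies the coinvariants with $\Z$. The obstruction vanishes, and Theorem \ref{extension} applies.
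\end{proof}

\end{document}
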